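\documentclass[12pt]{amsart}
\usepackage[top=1in, bottom=1in, left=1.1in, right=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremx}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\KK}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Om}[1]{\Omega^{(#1)}_R}
\newcommand{\pd}{\operatorname{pd}}
\newcommand{\hgt}{\operatorname{ht}}
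\newcommand{\edim}{\operatorname{edim}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ch}{\operatorname{char}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Fitt}{\operatorname{Fitt}}
\newcommand{\coker}{\operatorname{coker}}

\begin{document}

\title{Higher-order differentials and complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a version of Vasconcelos' Conjecture for differentials of arbitrary order: in characteristic zero, a variety is a local complete intersection if its module of differentials of some order has finite projective dimension. We then determine, in every characteristic, when the modules of higher-order differentials of a complete intersection are $k$-torsion-free. This extends a theorem of J. Lipman and answers a question of H. de Alba and D. Duarte. Finally, in characteristic zero, we characterize the varieties whose differentials up to a given order have finite projective dimension.
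\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $R$ be a local ring of an algebraic variety. Many properties of $R$ can be read from the homological behavior of its module of K\"ahler differentials $\Omega_R$. For example, D. Ferrand and W. V. Vasconcelos proved that $R$ is a complete intersection exactly when $\pd\Omega_R\leq 1$ \cite{Fer,Vas68}. Vasconcelos conjectured that, in characteristic zero, the finiteness of $\pd\Omega_R$ is already enough \cite{Vas78}. E. Platte showed that this condition makes $R$ quasi-Gorenstein \cite{Pla}, L. Avramov and J. Herzog proved the conjecture for graded rings \cite{AH}, and B. Briggs proved its counterpart for conormal modules \cite{Bri}. We refer to \cite{HBI} for a recent account.

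The module $\Omega_R$ is the first member of a sequence. For each $n\geq 1$, the module $\Om{n}$ of differentials of order $n$ represents the differential operators of order at most $n$ that kill the constants \cite{EGA,Nak}. Much less is known about these modules, and the main results concern hypersurfaces. A. Erdo\u{g}an showed that $\pd\Om{n}\leq 1$ for hypersurfaces in characteristic zero \cite{Erd}, and P. Barajas and D. Duarte removed the restriction on the characteristic \cite{BD}. Our first main result goes in the opposite direction. It establishes the analog of Vasconcelos' Conjecture in every order.

\begin{theoremx}[{see Theorem \ref{ThmVasc}}]\label{MainVasc}
Suppose that $\ch(\KK)=0$. If $\Om{n}$ has finite projective dimension for some $n\geq 1$, then $R$ is a complete intersection.
\end{theoremx}

The proof treats all orders at once, including the classical case $n=1$, but our concern is with $n\geq 2$. In that range $\Omega_R$ is only a quotient of $\Om{n}$, and the hypothesis gives no direct information about it.

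We next ask how $\Om{n}$ behaves when $R$ is a complete intersection. In order one, J. Lipman proved that $\Omega_R$ is torsion-free if and only if $R$ is normal, and reflexive if and only if $R$ is non-singular in codimension two \cite{Lip}. For hypersurfaces, the first statement was extended to every order by Barajas and Duarte \cite{BD}. Later, H. de Alba and Duarte showed that, still for hypersurfaces, $\Om{n}$ is $k$-torsion-free if and only if $R$ is non-singular in codimension $k$. They left open whether this criterion and the bound $\pd \Om{n}\leq 1$ hold for complete intersections \cite[Section 4]{dAD}.

We show that both fail, and we find the statements that replace them. These involve the embedding codimension $c(\p)=\edim R_\p-\hgt\p$.

\begin{theoremx}[{see Theorem \ref{ThmLipman}}]\label{MainLipman}
Let $(R,\m)$ be a complete intersection, and let $n,k\geq 1$. Then, $\Om{n}$ is $k$-torsion-free if and only if
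$$
\hgt\p\geq \min\{n,c(\p)\}+k
$$
for every prime $\p$ in the singular locus of $R$. In this case, $\pd\Om{n}=\min\{n,c(\m)\}$.
\end{theoremx}

Theorem \ref{MainLipman} holds in every characteristic. If $n=1$ or if $R$ is a hypersurface, the minimum equals one at each singular prime, and we recover the results mentioned above.

In contrast with the case of order one, the converse of Theorem \ref{MainVasc} is false. Our last main result identifies the missing condition.

\begin{theoremx}[{see Theorem \ref{ThmClass} and Corollary \ref{CorClass}}]\label{MainClass}
Suppose that $\ch(\KK)=0$. The modules $\Om{1},\ldots,\Om{n}$ have finite projective dimension if and only if $R$ is a complete intersection and $\hgt\p\geq\min\{n,c(\p)\}$ for every prime $\p$. In particular, $\Om{2}$ has finite projective dimension if and only if $R$ is a complete intersection that is a hypersurface in codimension one.
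\end{theoremx}

We now describe our methods and their sources. For Theorem \ref{MainVasc} we lift a derivation to the minimal model of $R$, a technique found in the work of Avramov and Herzog \cite{AH}, S. Iyengar \cite{Iye}, and Briggs \cite{Bri}. We measure this derivation along a formal curve, and we construct it using the ring structure of the principal parts. For Theorem \ref{MainLipman} we use a truncated Koszul complex on the Taylor expansions of the equations. Its graded pieces are the complexes that Avramov used to study symmetric algebras \cite{Avr81}. Inequalities between $c(\p)$ and $\hgt\p$ also occur in the work of A. Simis, B. Ulrich, and Vasconcelos on the symmetric algebra of $\Omega_R$ \cite{SUV}. Theorem \ref{MainClass} needs, in addition, a trace computation. It is modeled on the formulas that express a length through Jacobian determinants \cite{SS,ALJ}.

\medskip

\noindent\textbf{Convention: }We fix an algebraically closed field $\KK$. A variety is a reduced scheme of finite type over $\KK$. Unless we say otherwise, $(R,\m)$ is the local ring of a variety at a point, which need not be closed. Modules are finitely generated, and complexes are indexed homologically.

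%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Higher-order differentials and Koszul complexes}\label{SecBack}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

This section contains the basic definitions. It also introduces a complex that resolves the principal parts of a complete intersection whose singular locus is small enough.

\begin{definition}[{\cite{EGA,Nak}}]
Let $I_R$ be the kernel of the multiplication map $R\otimes_\KK R\to R$. The \textit{principal parts} and the \textit{differentials of order $n$} of $R$ are
$$
\cP^n_R=(R\otimes_\KK R)/I_R^{n+1}\qquad\hbox{and}\qquad \Om{n}=I_R/I_R^{n+1}.
$$
Both are $R$-modules through the left factor. For $g\in R$, we write $dg=1\otimes g-g\otimes 1$.
\end{definition}

These constructions commute with localization, and $\Om{1}=\Omega_R$. Since $\cP^n_R=R\oplus\Om{n}$, we may use either module to study torsion or projective dimension.

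\begin{definition}
Suppose that $R$ is Gorenstein. An $R$-module $M$ is \textit{$k$-torsion-free} if $\depth M_\p\geq\min\{k,\hgt\p\}$ for every prime $\p$.
\end{definition}

For Gorenstein rings, this agrees with the notion of M. Auslander and M. Bridger \cite{AB}. It means torsion-free for $k=1$ and reflexive for $k=2$.

A \textit{presentation} of $R$ is an isomorphism $R\cong Q/\fa$, where $(Q,\n)$ is a local ring of a smooth variety. It is \textit{minimal} if $\fa\subseteq\n^2$. Minimal presentations exist because $\KK$ is perfect. Choose $x_1,\ldots,x_e\in Q$ whose differentials form a basis of $\Omega_Q$. Then, $\cP^n_Q=Q[u_1,\ldots,u_e]/(u)^{n+1}$, where $u_i=dx_i$ \cite[Section 16.11]{EGA}. We set
$$
A_n=R\otimes_Q\cP^n_Q=R[u]/(u)^{n+1},
$$
and $A_n=0$ for $n<0$. For $f\in\fa$, the images of $1\otimes f$ in the rings $A_n$ define the Taylor expansion
$$
F=\sum_{i}\frac{\partial f}{\partial x_i}u_i+(\hbox{terms of higher degree in }u)\in R[[u]],
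$$
which has no constant term. If $\fa=(f_1,\ldots,f_c)$, then $\cP^n_R=A_n/(F_1,\ldots,F_c)$.

For the rest of this section, we assume that $\fa$ is generated by a regular sequence $f_1,\ldots,f_c$.

\begin{definition}
For $0\leq j\leq c$, we denote by $C(n,j)$ the complex with terms
$$
C(n,j)_i={\textstyle\bigwedge^i}R^j\otimes_R A_{n-i}
$$
and with the Koszul differential on $F_1,\ldots,F_j$. For a prime $\p$, we denote by $j-\rho_j(\p)$ the rank of the Jacobian matrix of $f_1,\ldots,f_j$ over the residue field $\kappa(\p)$.
\end{definition}

The differential is well defined because multiplication by an element of $(u)$ gives a map $A_{m-1}\to A_m$. The terms of $C(n,j)$ are free $R$-modules, and $H_0(C(n,c))=\cP^n_R$. Since $\KK$ is perfect, the Jacobian criterion gives
$$
\rho_j(\p)\leq\rho_c(\p)=c(\p).
$$

\begin{lemma}\label{LemmaLength}
The largest integer $i$ such that $H_i(C(n,j)\otimes_R\kappa(\p))\neq 0$ is $\min\{n,\rho_j(\p)\}$.
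\end{lemma}

\begin{proof}
Set $\kappa=\kappa(\p)$, $\rho=\rho_j(\p)$, and $\ell=\min\{n,\rho\}$. We give weight $i+|\alpha|$ to $\bigwedge^i\kappa^j\otimes u^\alpha$. The differential does not decrease weights, so they define a filtration of $C(n,j)\otimes\kappa$. For $0\leq m\leq n$, the graded piece of weight $m$ is the corresponding strand of the Koszul complex on $j$ linear forms in $\kappa[u]$. These forms span a space of dimension $j-\rho$. Then, the $i$-th homology of this strand is
$$
{\textstyle\bigwedge^i}\kappa^\rho\otimes_\kappa\operatorname{Sym}^{m-i}(\kappa^{e-j+\rho}).
$$
It vanishes for $i>\ell$, and so does the homology of $C(n,j)\otimes\kappa$.

If $\ell=0$, we are done, because $H_0(C(n,j)\otimes\kappa)$ surjects onto $\kappa$. Suppose that $\ell>0$. Then, $e-j+\rho>0$, and the strand of weight $n$ has nonzero homology in degree $\ell$. This strand is a subcomplex, and the quotient has no homology in degree $\ell+1$. Hence, $H_\ell(C(n,j)\otimes\kappa)\neq 0$.
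\end{proof}

We use the Acyclicity Lemma of C. Peskine and L. Szpiro \cite{PS} in the following form. If $0\to L_s\to\cdots\to L_0$ is a complex of free modules over a local ring of depth at least $s$, and $H_i(L)$ has finite length for $i>0$, then $H_i(L)=0$ for $i>0$.

\begin{proposition}\label{PropResolution}
Let $\p$ be a prime such that $\min\{n,\rho_j(\q)\}\leq\hgt\q$ for every prime $\q\subseteq\p$. Then, $H_i(C(n,j))_\p=0$ for $i>0$, and
$$
\pd_{R_\p} H_0(C(n,j))_\p=\min\{n,\rho_j(\p)\}.
$$
\end{proposition}

\begin{proof}
By Lemma \ref{LemmaLength}, $C(n,j)_\p$ is homotopy equivalent to a minimal complex of free modules of length $\min\{n,\rho_j(\p)\}\leq\depth R_\p$. By induction on $\hgt\p$, its homology in positive degrees has finite length. By the Acyclicity Lemma, this minimal complex is a resolution.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
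\section{A higher-order version of Vasconcelos' Conjecture}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section $\KK$ has characteristic zero, and $R$ is no longer assumed to be a complete intersection. We first collect the facts about minimal models needed for Theorem \ref{ThmVasc}.

\begin{definition}[{\cite[Section 7.2]{Avr98}}]
Let $R=Q/\fa$ be a minimal presentation. A \textit{minimal model} of $R$ is a differential graded (dg) $Q$-algebra $\cA=Q[Y]$ with the following properties.
\begin{itemize}
\item It is the free graded-commutative $Q$-algebra on a set $Y=\bigsqcup_{i\geq 1}Y_i$, where $Y_i$ is a finite set of variables of degree $i$.
\item We have $H_0(\cA)=R$, and $H_i(\cA)=0$ for $i>0$.
\item For $i\geq 1$ and $y\in Y_{i+1}$, we have
\begin{equation}\label{EqLinear}
\partial y=\sum_{z\in Y_i}a_{zy}\,z+q_y,\qquad\hbox{with } a_{zy}\in\n\hbox{ and } q_y\in (Y)^2.
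\end{equation}
\end{itemize}
\end{definition}

Minimal models always exist. We need two classical results about them.

\begin{theorem}[{\cite{Gul}, \cite[Theorems 7.2.6 and 7.3.3]{Avr98}}]\label{ThmGul}
If $Y_i$ is empty for $i\gg 0$, then $R$ is a complete intersection.
\end{theorem}

\begin{theorem}[{\cite[Sections 5 and 9]{Qui}}]\label{ThmQui}
The free modules $RY_i$, with the matrices $(a_{zy})$ as differentials, represent the cotangent complex of $R$ over $Q$. In particular, if $R_\q$ is regular, then the complex $RY\otimes_R\kappa(\q)$ is exact in degrees $i\geq 2$.
\end{theorem}

\begin{remark}\label{RemSemifree}
Let $M$ be an $R$-module of finite projective dimension. There is a dg $\cA$-module $G$ with $H(G)=H_0(G)=M$ that is free over $\cA$ on a finite homogeneous basis in degrees $0,\ldots,\pd M$.

Indeed, we start with one basis element of degree zero for each minimal generator of $M$. At each later step, we adjoin basis elements that kill a minimal set of generators of the lowest unwanted homology. Since $\cA\to R$ is a quasi-isomorphism, $R\otimes_\cA G$ is a free resolution of $M$. A unit entry in its differential would give a relation with a unit coefficient among minimal generators. Thus, this resolution is minimal, and the bound on the degrees follows.
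\end{remark}

Let $V=\KK[[t]]$, and let $\ord$ denote the order in $t$. Suppose that $R$ is the local ring of a closed point and that $\dim R>0$. An \textit{admissible arc} is a local $\KK$-algebra map $\gamma:R\to V$ whose kernel $\q$ is different from $\m$ and such that $R_\q$ is regular. We obtain one by parametrizing a branch of an irreducible curve that contains the point and meets the smooth locus. We view $V$ as an $R$-module through $\gamma$.

The following criterion says that a derivation which lowers orders along $\gamma$ can factor through a module of finite projective dimension only for complete intersections.

\begin{lemma}\label{LemmaKey}
Let $\gamma$ be an admissible arc and $M$ an $R$-module of finite projective dimension. Suppose that there exist a $\KK$-derivation $\delta:R\to M$ and an $R$-linear map $\lambda:M\to V$ such that
$$
\ord\lambda(\delta(g))<\ord\gamma(g)
$$
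for every $g\in\m$ with $\gamma(g)\neq 0$. Then, $R$ is a complete intersection.
\end{lemma}

\begin{proof}
We also write $\gamma$ and $\delta$ for their compositions with $Q\to R$. Suppose that $R$ is not a complete intersection. If all the matrices $(\gamma(a_{zy}))$ were zero in large degrees, then $Y_i$ would be empty for $i\gg0$ by Theorem \ref{ThmQui}. This contradicts Theorem \ref{ThmGul}. Hence, there is $i\geq\max\{1,\pd M\}$ such that
$$
r=\min\{\ord\gamma(a_{zy})\;|\;z\in Y_i,\ y\in Y_{i+1}\}
$$
is finite. We fix $z_0\in Y_i$ and $y_0\in Y_{i+1}$ that attain this minimum, and we set $B=V/(t^r)$.

Let $G$ be as in Remark \ref{RemSemifree}, and let $\overline{w}\in M$ denote the class of $w\in G_0$. We first lift $\delta$ to a $\KK$-derivation $D:\cA\to G$ of degree zero with $\partial D=D\partial$. Since $\Omega_Q$ is free, $\delta$ lifts to a derivation $D:Q\to G_0$. Suppose that $D$ is defined on the variables of degree less than $|y|$. If $|y|=1$, then $D(\partial y)$ has class zero in $M$, because $\partial y\in\fa$. If $|y|>1$, then $D(\partial y)$ is a cycle of positive degree. In both cases it is a boundary, and we choose $D(y)$ with $\partial D(y)=D(\partial y)$.

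We now define a $Q$-linear map $\Lambda:G_i\to B$. For $\alpha\in\cA_i$, let $\beta(\alpha)\in B$ be the image of the coefficient of the monomial $z_0$ in $\alpha$. For a basis element $b$ of $G$ and $\alpha\in\cA_{i-|b|}$, we set
$$
\Lambda(\alpha b)=
\begin{cases}
\beta(\alpha)\lambda(\overline{b}) & \hbox{if } |b|=0,\\
0 & \hbox{if } |b|>0.
\end{cases}
$$
The map $\beta$ is $Q$-linear and vanishes on $(Y)^2$. Then, for homogeneous $\alpha\in\cA$ and $w\in G$ with $|\alpha|+|w|=i$, we have
\begin{align}
\Lambda(\alpha w)&=\beta(\alpha)\lambda(\overline{w}) &&\hbox{if } |w|=0,\label{EqL1}\\
\Lambda(\alpha w)&=0 &&\hbox{if } |w|>0\hbox{ and }|\alpha|>0.\label{EqL2}
\end{align}

We note that $\beta(\partial\alpha)=0$ for every $\alpha\in\cA_{i+1}$. If $\alpha$ is a variable, this follows from the choice of $r$. If $\alpha\in(Y)^2$, it follows because $\partial\alpha\in(Y)^2+\fa\cA$.

We claim that $\Lambda(\partial G_{i+1})=0$. Since $G$ has no basis element of degree greater than $i$, the module $G_{i+1}$ is spanned by products $\alpha b$ with $|\alpha|>0$. We have
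$$
\partial(\alpha b)=\partial(\alpha)b\pm\alpha\,\partial(b).
$$
The first summand is killed by $\Lambda$: by definition if $|b|>0$, and because $\beta(\partial\alpha)=0$ if $|b|=0$. The second summand is zero if $|b|=0$. If $|b|=1$, it is killed by \eqref{EqL1}, because $\overline{\partial b}=0$. If $|b|>1$, it is killed by \eqref{EqL2}. This proves the claim.

As a consequence, $\Lambda(D(\partial y_0))=\Lambda(\partial D(y_0))=0$. On the other hand, \eqref{EqLinear} gives
$$
D(\partial y_0)=\sum_{z\in Y_i}z\,D(a_{zy_0})+\sum_{z\in Y_i}a_{zy_0}D(z)+D(q_{y_0}).
$$
The map $\Lambda$ kills the second sum, because each $a_{zy_0}$ is zero in $B$. It kills $D(q_{y_0})$ by the Leibniz rule and \eqref{EqL2}. By \eqref{EqL1}, it sends the first sum to the class of $\lambda(\delta(a_{z_0y_0}))$. Therefore,
$$
\ord\lambda(\delta(a_{z_0y_0}))\geq r=\ord\gamma(a_{z_0y_0}).
$$
Since $a_{z_0y_0}\in\n$, this contradicts our hypothesis.
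\end{proof}

For $s\in R$, the map $g\mapsto (ds)^{n-1}dg$ is a derivation with values in $\cP^n_R$. However, we do not apply Lemma \ref{LemmaKey} to $M=\cP^n_R$, because along a singular arc the values of this derivation can be too divisible in $V\otimes_R\cP^n_R$. We use instead that these values are annihilated by $ds$.

\begin{theorem}\label{ThmVasc}
Suppose that $\ch(\KK)=0$. If $\pd\Om{n}<\infty$ for some $n\geq 1$, then $R$ is a complete intersection.
\end{theorem}

\begin{proof}
The locus where a coherent sheaf has finite projective dimension is open, and localizations of complete intersections are complete intersections. Then, we may assume that $R$ is the local ring of a closed point. We may also assume that $\dim R>0$. Let $\gamma$ be an admissible arc. We choose $s\in\m$ such that $a=\ord\gamma(s)\geq 1$ is as small as possible.

We first construct $M$ and $\delta$. Consider the complex
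$$
E:\quad 0\to\cP^n_R\xrightarrow{\ \cdot\, ds\ }\cP^n_R\to 0,
$$
placed in degrees $0$ and $-1$. Its terms have finite projective dimension. Then, there is a quasi-isomorphism $L\to E$, where $L$ is a bounded complex of free $R$-modules. We set $M=\coker(L_1\to L_0)$. Since $H_i(L)=0$ for $i>0$, we have $\pd M<\infty$. Moreover,
$$
(0:_{\cP^n_R}ds)=H_0(E)\cong H_0(L)=\ker(M\to L_{-1})\subseteq M.
$$
We define $\delta:R\to H_0(E)\subseteq M$ by $\delta(g)=(ds)^{n-1}dg$. This is a $\KK$-derivation, because $d(gh)=g\,dh+h\,dg+dg\,dh$ and $I_R^{n+1}$ is zero in $\cP^n_R$.

We now construct $\lambda$. Let
$$
W=H_0(V\otimes_R L)=\ker(V\otimes_R M\to V\otimes_R L_{-1}).
$$
The quotient $(V\otimes_RM)/W$ is torsion-free over $V$, so there is a $V$-linear retraction $V\otimes_RM\to W$. The map $L\to E$ induces a map from $W$ to
$$
W'=H_0(V\otimes_RE)=(0:_{V\otimes_R\cP^n_R}ds).
$$
We obtain an $R$-linear map $\varphi:M\to V\otimes_RM\to W\to W'$, and $\varphi(\omega)=1\otimes\omega$ for every $\omega\in H_0(E)$.

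We have $V\otimes_R\cP^n_R=(V\otimes_\KK R)/J^{n+1}$, where $J$ is generated by the elements $dg=1\otimes g-\gamma(g)\otimes 1$. Consider the $V$-algebra map
$$
\pi:V\otimes_\KK R\to\KK[[t,w]],\qquad \pi(1\otimes g)=\gamma(g)(t+tw).
$$
By the choice of $a$, we have $\pi(J)\subseteq(t^aw)$. If $\theta=t\frac{d}{dt}$, then
$$
\pi(dg)\equiv w\,\theta(\gamma(g))\pmod{w^2}.
$$
Since $\ch(\KK)=0$, the operator $\theta$ preserves the order of every nonzero element of $tV$. In particular, $\pi(ds)$ is a unit times $t^aw$.

Suppose that $h\in V\otimes_\KK R$ represents an element of $W'$. Then, $h\,ds\in J^{n+1}$, and so $\pi(h)\in(t^aw)^n$. We define
$$
\mu(h)=\left.\frac{\pi(h)}{(t^aw)^n}\right|_{w=0}\in V.
$$
This expression vanishes on $J^{n+1}$. Thus, it gives a $V$-linear map $\mu:W'\to V$. We set $\lambda=\mu\circ\varphi$. Then,
$$
\lambda(\delta(g))=t^{-na}\,\theta(\gamma(s))^{n-1}\,\theta(\gamma(g)).
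$$
If $g\in\m$ and $\gamma(g)\neq0$, this series has order $\ord\gamma(g)-a$. Hence, $R$ is a complete intersection by Lemma \ref{LemmaKey}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Higher-order differentials of complete intersections}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We now return to complete intersections and to the notation of Section \ref{SecBack}. Proposition \ref{PropResolution} describes $\Om{n}$ as long as $\min\{n,c(\p)\}\leq\hgt\p$ for all $\p$. To prove Theorems \ref{MainLipman} and \ref{MainClass}, we study what happens where this inequality first fails.

\subsection{Torsion}

In this subsection $\KK$ has arbitrary characteristic. We write $\Gamma_\m(N)$ for the submodule of elements of $N$ that are killed by a power of $\m$.

\begin{lemma}\label{LemmaDepthZero}
Let $R$ be a complete intersection of dimension $d$. Suppose that $\min\{n,c(\m)\}\geq d$, and that $\min\{n,c(\q)\}\leq\hgt\q$ for every prime $\q\neq\m$. Then, $\depth\cP^n_R=0$.
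\end{lemma}

\begin{proof}
We take a minimal presentation. Then, $c=c(\m)\geq d$, and the Jacobian matrix has entries in $\m$. Set
$$
N_j=H_0(C(n,j))\qquad\hbox{and}\qquad N_j'=H_0(C(n-1,j)).
$$
We show by induction on $j$ that $\Gamma_\m(N_j)\neq 0$ for $d\leq j\leq c$. This suffices, because $N_c=\cP^n_R$.

We have $\min\{n,\rho_d(\m)\}=d$, and $\rho_d(\q)\leq c(\q)$ for every prime $\q$. Then, $\pd N_d=d$ by Proposition \ref{PropResolution}. The Auslander--Buchsbaum formula gives $\Gamma_\m(N_d)\neq0$.

Suppose that $\Gamma_\m(N_j)\neq 0$ for some $j<c$. The complex $C(n,j+1)$ is the mapping cone of multiplication by $F_{j+1}$ from $C(n-1,j)$ to $C(n,j)$. Thus, we have an exact sequence
$$
H_1(C(n,j+1))\to N_j'\xrightarrow{\ F_{j+1}\ }N_j\to N_{j+1}\to 0.
$$
The first term has finite length, by Proposition \ref{PropResolution} applied to the primes different from $\m$. Then,
$$
\Gamma_\m(N_j)\cap F_{j+1}N_j'=F_{j+1}\Gamma_\m(N_j'),
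$$
and so $\Gamma_\m(N_j)/F_{j+1}\Gamma_\m(N'_j)$ embeds in $\Gamma_\m(N_{j+1})$.

Since the linear part of $F_{j+1}$ has coefficients in $\m$, we can write $F_{j+1}=\sum_ih_iu_i$ with $h_i\in(\m,u)$. Multiplication by $u_i$ is an $R[u]$-linear map $N_j'\to N_j$, so it sends $\Gamma_\m(N_j')$ into $\Gamma_\m(N_j)$. Hence,
$$
F_{j+1}\Gamma_\m(N_j')\subseteq(\m,u)\,\Gamma_\m(N_j).
$$
This is a proper submodule of $\Gamma_\m(N_j)$, by Nakayama's Lemma over $A_n$. We conclude that $\Gamma_\m(N_{j+1})\neq 0$.
\end{proof}

\begin{theorem}\label{ThmLipman}
Let $R$ be a complete intersection, and let $n,k\geq1$. Then, $\Om{n}$ is $k$-torsion-free if and only if
\begin{equation}\label{EqLipman}
\hgt\p\geq\min\{n,c(\p)\}+k
\end{equation}
for every prime $\p$ in the singular locus. In this case, $\pd\Om{n}=\min\{n,c(\m)\}$.
\end{theorem}

\begin{proof}
We work with $\cP^n_R$. We note that $c(\p)=0$ if and only if $R_\p$ is regular.

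Suppose that \eqref{EqLipman} holds at every singular prime. By Proposition \ref{PropResolution}, $(\cP^n_R)_\p$ has projective dimension $\min\{n,c(\p)\}$ for every prime $\p$. Then, its depth is $\hgt\p$ at the regular primes, and at least $k$ at the singular ones. Hence, $\cP^n_R$ is $k$-torsion-free.

Conversely, suppose that \eqref{EqLipman} fails at some singular prime. After localizing at a prime that is minimal with this property, we may assume that it fails only at $\m$. Let $d=\dim R$ and $\ell=\min\{n,c(\m)\}\geq 1$. We have $d\geq 1$ because $R$ is reduced. If $\ell\leq d$, then Proposition \ref{PropResolution} gives
$$
\depth\cP^n_R=d-\ell<\min\{k,d\}.
$$
If $\ell>d$, then $\depth\cP^n_R=0$ by Lemma \ref{LemmaDepthZero}. In both cases, $\cP^n_R$ is not $k$-torsion-free.
\end{proof}

\begin{remark}
Let $R$ be a normal complete intersection of dimension two and embedding dimension four. For instance, we may take the vertex of the cone over a smooth intersection of two quadrics in $\mathbb{P}^3$. Then, $\Omega_R$ is torsion-free of projective dimension one. For every $n\geq2$, the module $\Om{n}$ has projective dimension two by Proposition \ref{PropResolution}, and it has torsion by Theorem \ref{ThmLipman}. Therefore, neither of the statements for hypersurfaces in \cite{BD,dAD} extends unchanged to complete intersections.
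\end{remark}

\subsection{Projective dimension}

We need a lemma on modules killed by the Jacobian ideal. It is applied over an extension of $\KK$, so we state it for any field of characteristic zero.

\begin{lemma}\label{LemmaTrace}
Let $\LL$ be a field of characteristic zero and $S=\LL[x_1,\ldots,x_e]_{(x)}$. Let $T=S/(f_1,\ldots,f_c)$, where the polynomials $f_1,\ldots,f_c$ form a regular sequence in $S$. Let $N\neq0$ be a $T$-module of finite length that is killed by the $c\times c$ minors of $(\partial f_j/\partial x_i)$. Then, $\pd_TN=\infty$.
\end{lemma}

\begin{proof}
Set $d=e-c$. We write $f_j(x)-f_j(y)=\sum_ih_{ij}(x,y)(x_i-y_i)$, so that $h_{ij}(x,x)=\partial f_j/\partial x_i$.

For the moment, let $N$ be any $T$-module of finite length. We let $x_i$ act on $S\otimes_\LL N$ through the first factor, and $y_i$ act as $x_i$ on the second one. The Koszul complex
$$
K=S\otimes_\LL N\otimes_\LL{\textstyle\bigwedge}(\eta_1,\ldots,\eta_e),\qquad\partial\eta_i=x_i-y_i,
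$$
is a free resolution of $N$ over $S$. Let $\sigma_j$ denote multiplication by $\sum_ih_{ij}(x,y)\eta_i$. These operators anticommute and have square zero, and $\partial\sigma_j+\sigma_j\partial=f_j(x)$. By the Shamash--Eisenbud construction \cite[Section 7]{Eis}, a free resolution of $N$ over $T$ is given by
$$
U=\bigoplus_{\alpha\in\NN^c}(T\otimes_SK)\tau^\alpha,\qquad
\partial(v\tau^\alpha)=\partial(v)\tau^\alpha+\sum_{j:\,\alpha_j>0}\sigma_j(v)\,\tau^\alpha/\tau_j,
$$
where each $\tau_j$ has degree two.

We define $\psi:U_d\to T\otimes_\LL N$ to be zero on the summands with $\alpha\neq0$, and by
$$
\sigma_1\cdots\sigma_c(v)=\psi(v)\,\eta_1\cdots\eta_e\qquad\hbox{for } v\in T\otimes_SK_d.
$$
This is a cocycle. Indeed, over $T$ the operator $\sigma_1\cdots\sigma_c$ commutes with the Koszul differential up to sign, it vanishes on $T\otimes_SK_{d+1}$, and its product with each $\sigma_j$ is zero. The class $[\psi]\in\Ext^d_T(N,T)\otimes_\LL N$ corresponds to a map
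$$
\Psi_N:\Hom_\LL(N,\LL)\to\Ext^d_T(N,T).
$$
This map is natural in $N$. In particular, it is $T$-linear.

We claim that $\Psi_N$ is an isomorphism. Since $T$ is Gorenstein of dimension $d$, both sides are exact functors on modules of finite length, and both have dimension one for $N=\LL$. Then, it suffices to show that $\Psi_\LL\neq0$. For $N=\LL$, the homology of $T\otimes_SK$ is $\Tor^S(T,\LL)$, which is the exterior algebra on the classes of the cycles $\sigma_j(1)$. Hence, $\sigma_1\cdots\sigma_c(1)$ is not a boundary. By the self-duality of the Koszul complex, the restriction of $\psi$ to the subcomplex $T\otimes_SK\subseteq U$ is not a coboundary. This proves the claim.

Now let $N$ be as in the statement, and suppose that $\pd_TN<\infty$. Then, $\pd_TN=d$, and so $\Ext^d_T(N,-)$ is right exact. Thus,
$$
\Ext^d_T(N,N)\cong\Ext^d_T(N,T)\otimes_TN\cong\Hom_\LL(N,\LL)\otimes_TN.
$$
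Let $\psi'$ be the composition of $\psi$ with the multiplication map $T\otimes_\LL N\to N$. Under these isomorphisms, $[\psi']$ corresponds to $\sum_ib_i^*\otimes b_i$, where $\{b_i\}$ is an $\LL$-basis of $N$ and $\{b_i^*\}$ is its dual basis. This element is nonzero, because evaluation sends it to $\dim_\LL N\neq0$ in $\LL$. However, the coefficients of $\psi'$ are, up to sign, the $c\times c$ minors of $(h_{ij}(x,x))$, and these kill $N$. Then, $\psi'=0$, a contradiction.
\end{proof}

\begin{theorem}\label{ThmClass}
Suppose that $\ch(\KK)=0$, and let $n\geq1$. The following are equivalent:
\begin{itemize}
\item[(i)] $\pd\Om{m}<\infty$ for $1\leq m\leq n$;
\item[(ii)] $R$ is a complete intersection, and $\min\{n,c(\p)\}\leq\hgt\p$ for every prime $\p$.
\end{itemize}
If they hold, then $\pd\Om{m}=\min\{m,c(\m)\}$ for $1\leq m\leq n$.
\end{theorem}

\begin{proof}
Proposition \ref{PropResolution} shows that (ii) implies (i) and the last formula.

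Suppose that (i) holds. By Theorem \ref{ThmVasc}, $R$ is a complete intersection. If the inequality in (ii) fails, we may localize and assume that it fails only at $\m$. We take a minimal presentation and set $d=\dim R$. Then, $c\geq d+1$ and $n\geq d+1$.

Let $C=C(d+1,c)$. This complex has length $d+1$, and its homology in positive degrees has finite length by Proposition \ref{PropResolution}. By (i), the module $H_0(C)=\cP^{d+1}_R$ has a free resolution $L$ of length at most $d$. Let $E$ be the mapping cone of a comparison map $C\to L$. Then, $E$ is a complex of free modules in degrees $0,\ldots,d+2$ with homology of finite length, and $H_0(E)=H_1(E)=0$. The Acyclicity Lemma, applied to $E_{d+2}\to\cdots\to E_2$, shows that $H_i(E)=0$ for $i>2$.

Since $R$ is Cohen--Macaulay and $H_2(E)$ has finite length, $\Hom_R(E,R)$ has cohomology only in degree $d+2$, and this cohomology has finite length. The differential $E_{d+2}\to E_{d+1}$ is, up to sign, the differential $C_{d+1}\to C_d$. Hence,
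$$
N=\coker\big(\Hom_R(C_d,R)\to\Hom_R(C_{d+1},R)\big)
$$
has finite length and finite projective dimension.

We have $C_{d+1}=\bigwedge^{d+1}R^c$ and $C_d=\bigwedge^dR^c\otimes_RA_1$, so the map between them involves only the linear parts of $F_1,\ldots,F_c$. Therefore,
$$
N\cong{\textstyle\bigwedge^{d+1}}\coker\Big(R^e\xrightarrow{(\partial f_j/\partial x_i)}R^c\Big).
$$
The cokernel needs $c\geq d+1$ generators, and so $N\neq0$. In addition, $N$ is killed by the ideal $\Fitt_{e-c}(\Omega_R)$ of $c\times c$ minors of the Jacobian matrix.

It remains to pass to a rational point. Let $z_1,\ldots,z_r\in R$ lift a transcendence basis of $R/\m$ over $\KK$, so that $e-c=d+r$. Then, $R$ contains $\LL_0=\KK(z_1,\ldots,z_r)$, and it is the local ring of a closed point of a scheme of finite type over $\LL_0$. The module $\Omega_{R|\LL_0}$ is the quotient of $\Omega_R$ by $r$ elements, so
$$
\Fitt_d(\Omega_{R|\LL_0})\subseteq\Fitt_{d+r}(\Omega_R).
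$$
Let $\LL$ be an algebraic closure of $\LL_0$, and let $T$ be the localization of $R\otimes_{\LL_0}\LL$ at a maximal ideal. The map $R\to T$ is flat and local, and its closed fiber is a field. Then, $T$ is a complete intersection of dimension $d$ of the form considered in Lemma \ref{LemmaTrace}. The module $T\otimes_RN$ is nonzero, has finite length and finite projective dimension, and is killed by the Jacobian ideal $\Fitt_d(\Omega_{T|\LL})$. This contradicts Lemma \ref{LemmaTrace}.
\end{proof}

\begin{corollary}\label{CorClass}
Suppose that $\ch(\KK)=0$.
\begin{itemize}
\item[(i)] We have $\pd\Om{2}<\infty$ if and only if $R$ is a complete intersection and $\edim R_\p\leq2$ for every prime $\p$ of height one.
\item[(ii)] We have $\pd\Om{n}<\infty$ for every $n$ if and only if $R$ is a complete intersection and $\edim R_\p\leq2\hgt\p$ for every prime $\p$.
\end{itemize}
\end{corollary}

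\begin{proof}
If $\pd\Om{2}<\infty$, then $R$ is a complete intersection by Theorem \ref{ThmVasc}. Thus, $\pd\Om{1}\leq1$ by Proposition \ref{PropResolution}. Both statements now follow from Theorem \ref{ThmClass}.
\end{proof}

\begin{remark}
Theorem \ref{ThmClass} fails in characteristic $p\geq3$. Let
$$
R=\KK[x,y,z]_{(x,y,z)}/(y^2-x^p,\ z^p-y^2z).
$$
This is a reduced complete intersection of dimension one with $c(\m)=2$. The entries of its Jacobian matrix generate the ideal $(y)$. Then, the last differential of $C(2,2)$ is $y$ times a split injection. Since $C(2,2)$ is generically acyclic, the image of this injection is the whole module of cycles of degree one. Hence, $\pd\Om{2}\leq1$.
\end{remark}

\begin{remark}
Two questions are not settled here. We do not know whether Theorem \ref{ThmVasc} holds in prime characteristic. In characteristic zero and for $n\geq3$, we do not know whether the finiteness of $\pd\Om{n}$ alone implies the inequalities in Theorem \ref{ThmClass}.
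\end{remark}

\end{document}
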